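\documentclass{article}

\usepackage[english]{babel}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\st}{\operatorname{st}}

\title{Monotonicity without a field\\ and a $p$-adic Trichotomy Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a $p$-adic counterpart of the Trichotomy Theorem of Peterzil and Starchenko. The setting is a compact ultrametric space with bounded branching, subject to a minimality condition on its definable subsets. No algebraic operations are assumed. We show that every non-trivial point has a neighbourhood which is either a definable abelian group on which definable functions are almost everywhere locally affine, or a definable copy of the valuation ring of a finite extension of $\Q_p$. The main tool is a Monotonicity Theorem whose proof uses no derivatives.
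\end{abstract}

\section{Introduction}

The Trichotomy Theorem of Peterzil and Starchenko \cite{PS} describes a sufficiently saturated $o$-minimal structure near each of its points. The structure is trivial there, or it looks like an interval in an ordered vector space, or it is an expansion of a real closed field. The hypothesis mentions only an order. The group and the field are part of the conclusion.

The $p$-adic theory has been built in the opposite direction, since $P$-minimality \cite{HM} starts from a field. There is nevertheless a natural replacement for the order.

\begin{definition}
For distinct points $x,y$ of an ultrametric space, let $[x,y]$ be the smallest ball containing both, and put $[x,x]=\{x\}$. The relation $z\in[x,y]$ is called \emph{betweenness}.
\end{definition}

Kuijpers and Leenknegt \cite{KL} proved a Local Monotonicity Theorem for $P$-minimal structures on $p$-adic fields: outside a finite set, a definable function is locally constant or locally preserves betweenness. This statement does not involve the field operations. Its proof does, because it rests on generic differentiability (which Johnson \cite{J} has since established for all $P$-minimal fields). In the $o$-minimal theory, monotonicity comes first and is then used to construct the field. This suggests the following question.

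\begin{question}
Is there a trichotomy for structures that are minimal with respect to betweenness? In particular, can $p$-adic fields be recovered from minimality alone?
\end{question}

We answer both parts positively. Even the characteristic of the field turns out to be forced by minimality.

\subsection{Trichotomy in the ultrametric context}

Cluckers and Leenknegt \cite{CL} introduced a weak language, without addition or multiplication, as a $p$-adic analogue of the language of order. Leenknegt \cite{L1,L2} studied structures lying between this language and the ring language. In the real case, Marker, Peterzil and Pillay \cite{MPP} showed that adding a non-semilinear semi-algebraic set to the semilinear sets makes multiplication definable on bounded intervals. The literal $p$-adic translation is false \cite{L2}, because of sets of the form $\{(x,y) : |y|=|f(x)|\}$. For this reason we express linearity in terms of functions.

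For $C$-minimal structures, groups were constructed by Maalouf \cite{M} in the locally modular case, and by Delon and Maalouf \cite{DM} under other hypotheses. Castle and Hasson \cite{CH} construct groups in a broad class of topological structures, under a linearity assumption. Castle, Hasson and Ye \cite{CHY} prove Zilber's trichotomy for strongly minimal structures definable in algebraically closed valued fields, where an ambient field is available for computing slopes. We know of no earlier result that produces a $p$-adic field when no field is given.

Our general plan is the classical one, used in \cite{MPP,PS}: one composes and adds curves through a point, and identifies curves that are tangent. The difficulty is to make sense of tangency with neither an order nor a derivative. We do this by attaching a locally compact tangent space to each infinitesimal ball, using only the tree of balls. Our Monotonicity Theorem shows that definable functions act on these spaces. It is deduced from Lemma \ref{lem:split}, which says that one cannot definably choose a non-empty proper part of every ball. The proof of that lemma uses an avoidance argument of the kind familiar from the construction of badly approximable numbers.

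\subsection{Basic definitions and facts}

Throughout, $X$ is a non-empty compact ultrametric space without isolated points. Its balls (of positive radius) are clopen and form a countable tree. Each ball is the disjoint union of its maximal proper subballs, which we call its \emph{children}. There are at least two of these, and \emph{we assume that there are at most $Q$}, for a fixed integer $Q$.

A subball has \emph{depth $k$} in $B$ if it is reached from $B$ by passing $k$ times to a child. We write $B^{(k)}$ for the $k$-th ancestor of $B$, taken to be $X$ if $B$ has fewer than $k$ proper ancestors. The \emph{hull} of a set with at least two points is the smallest ball containing it. A \emph{box} is a product of balls. A set $Y$ \emph{splits} $B$ if both $B\cap Y$ and $B\setminus Y$ are non-empty. Definable means definable with parameters.

\begin{definition}
A set $\cT$ of balls is \emph{$N$-thin} if there is a set of at most $N$ points that meets $B^{(N)}$ for every $B\in\cT$. It is \emph{thin} if it is $N$-thin for some $N$.

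A first order structure on $X$ is \emph{$u$-minimal} (ultrametrically minimal) if betweenness is definable and, for every definable family $(Y_c)$ of subsets of $X$, there is an $N$ such that the balls split by any one $Y_c$ form an $N$-thin set.
\end{definition}

In an $o$-minimal structure, every interval split by a given definable set contains one of finitely many points. Our condition is the same, with a margin of $N$ steps to allow for sets such as the $n$-th powers. It is also a weak, field-free form of the preparation property of Hensel minimality \cite{CHRV}.

For example, let $K$ be a \emph{$p$-adic field}, that is, a finite extension of $\Q_p$, with valuation ring $\cO_K$. Any $P$-minimal structure on $K$ induces a $u$-minimal structure on $\cO_K$. Indeed, by compactness, the members of a definable family are unions of boundedly many cells involving $n$-th powers with $n$ bounded. By Hensel's lemma, such a cell splits only balls within a bounded number of steps of a ball containing its center. Every reduct of this structure in which betweenness is definable is $u$-minimal as well.

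We use two theorems on topological groups and fields.

\begin{theorem}[Zelmanov \cite{Z}]\label{thm:zel}
Every infinite compact Hausdorff group has an infinite abelian subgroup.
\end{theorem}

\begin{theorem}[see {\cite[Chapter I]{W}}]\label{thm:local}
A non-discrete, totally disconnected, locally compact field is isomorphic to a $p$-adic field or to some $\F_q((t))$.
\end{theorem}

We also use three elementary facts. A non-empty compact Hausdorff semigroup contains an idempotent. A totally disconnected locally compact group has arbitrarily small compact open subgroups. A totally disconnected compact ring has arbitrarily small open ideals.

\subsection{Main results}

Fix a $u$-minimal structure on $X$. By a \emph{definable group} or \emph{definable ring} we mean one whose underlying set is a clopen subset of $X$ and whose operations are definable and continuous.

\begin{definition}
A point $a\in X$ is \emph{non-trivial} if there are balls $S$ and $U$ with $a\in U$, and a continuous definable function $F:S\times U\to X$ which is open and injective in each variable separately. Otherwise $a$ is \emph{trivial}.

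A definable abelian group $G$ is \emph{linear} if every definable function $F:G^n\to G$ is locally affine on a dense open set. Here $F$ is \emph{locally affine} at $c$ if $x\mapsto F(c+x)-F(c)$ is a continuous homomorphism on some open subgroup of $G^n$.
\end{definition}

\begin{theorem}[Trichotomy]\label{thm:main}
For every $a\in X$, exactly one of the following holds.
\begin{enumerate}
\item[(1)] The point $a$ is trivial.
\item[(2)] Some neighbourhood of $a$ is a linear definable abelian group with zero $a$.
\item[(3)] Some neighbourhood of $a$ is a definable ring with zero $a$, isomorphic as a topological ring to $\cO_K$, for a prime $p$ and a finite extension $K$ of $\Q_p$.
\end{enumerate}
In case (3), the structure induced on the ring is $u$-minimal for the metric of $K$.
\end{theorem}

The basic examples of the three cases are $\Z_p$ with betweenness alone, with betweenness and addition, and with its ring structure. As Zilber's principle predicts, the field is detected by families of plane curves.

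\begin{corollary}\label{cor:curves}
Case (3) holds at some point if and only if there is a definable family of functions $f_c:U\to X$, with $U$ a ball and $c$ ranging over a box in $X^2$, such that $f_c$ and $f_{c'}$ agree at only finitely many points whenever $c\neq c'$.
\end{corollary}

The next corollary shows that minimality leaves no room for non-linear functions in positive characteristic. It also gives a $p$-adic form of the theorem of Marker, Peterzil and Pillay.

\begin{corollary}\label{cor:groups}
\leavevmode
\begin{enumerate}
\item[(a)] Every definable abelian group of finite exponent is linear. This applies in particular to any $u$-minimal expansion of $(\F_q[[t]],+)$.
\item[(b)] Consider a reduct of the semi-algebraic structure on $\Z_p$ in which addition and betweenness are definable. Then either $(\Z_p,+)$ is linear, or multiplication is definable on all of $\Z_p$.
\end{enumerate}
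\end{corollary}

The proofs depend on a notion of monotonicity up to a bounded error.

\begin{definition}\label{def:mono}
A function $g$ is \emph{$N$-monotone} on a ball $B_0$ if it is constant there, or if its fibers in $B_0$ have at most $N$ points and the following holds for every ball $B\subseteq B_0$, where $D$ is the hull of $g(B)$:
\begin{enumerate}
\item[(i)] $g$ maps each child of $B$ onto a union of balls of depth $N$ in $D$,
\item[(ii)] $g$ maps each ball of depth $N$ in $B$ into a child of $D$.
\end{enumerate}
\end{definition}

A bijection between balls that preserves betweenness and its negation is $1$-monotone.

\begin{theorem}[Monotonicity]\label{thm:mono}
Let $(g_c)$ be a definable family of partial functions from $X$ to $X$. There is an $N$ such that, for every $c$, the balls in the domain of $g_c$ on which $g_c$ is not $N$-monotone form an $N$-thin set.
\end{theorem}

Compactness of $X$ is used throughout, and we do not treat theories without a compact model. This is comparable to the restriction to strictly $P$-minimal structures in \cite{KL}.

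Theorem \ref{thm:mono} is proved in Section \ref{sec:mono}. We construct the group in Section \ref{sec:group} and the field in Section \ref{sec:field}. The remaining statements are deduced in Section \ref{sec:end}.

\section{Proofs of the main results}

We begin with some observations on thin sets. A finite union of thin sets is thin. Adding all ancestors to an $N$-thin set leaves it $N$-thin. An $N$-thin set has at most $NQ^N$ members of any given depth $k$ in a given ball, whereas that ball has at least $2^k$ subballs of depth $k$. Call a point an \emph{end} of $\cT$ if all balls containing it belong to $\cT$. An $N$-thin set has at most $N$ ends.

Every ball has the form $[x,y]$, so we can quantify over balls and use them as parameters. For fixed $N$, being $N$-thin is a first order condition. Clopen subsets of $X^n$ are finite unions of boxes, hence definable.

A continuous function from an open subset of $X^n$ to $X$ will be called \emph{algebraic} if its graph is contained in a definable set with finite fibers over $X^n$. The function itself need not be definable.

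\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(a)] In a definable family of subsets of $X$, the members that contain no ball are finite, of bounded size.
\item[(b)] If countably many definable sets cover a box, one of them contains a subbox.
\item[(c)] A definable function on a box is continuous on some subbox.
\item[(d)] An algebraic function on a box is definable on some subbox.
\item[(e)] A definable function of one variable has finitely many infinite fibers. Their number is bounded in definable families.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y$ contains no ball, each point of $Y$ is an end of the set of balls split by $Y$. This gives (a). In particular, finiteness is a definable condition, and countable definable subsets of $X$ are finite. Infinite fibers contain balls, so a function has only countably many of them, and (e) follows.

We prove (b) by induction on the dimension $n$, the case $n=0$ being trivial. By Baire's theorem, it suffices to show that for definable $Z\subseteq X^n$, every box $P\times B\subseteq X^{n-1}\times X$ has a subbox not split by $Z$. For each $c\in P$, some ball $B'\subseteq B$ is contained in the fiber $Z_c$ or is disjoint from it. By induction, the same ball and the same alternative work for all $c$ in a subbox of $P$.

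For (c), the box is covered by the set of points of continuity and the boundaries of the preimages of balls. We have just seen that these boundaries contain no box, so (b) applies.

For (d), let the graph of $h$ be contained in $Z$, with all $Z_c$ finite. For a ball $B$, the set of those $c\in h^{-1}(B)$ for which $Z_c\cap B$ is a single point is definable, since $h^{-1}(B)$ is clopen. The function $h$ is definable on this set, and these sets cover the box.
\end{proof}

\subsection{Preliminary lemmas and definitions}

The following lemma says that the minimality condition remains true when the set is allowed to depend on the ball.

\begin{lemma}\label{lem:split}
Let $(Y_{c,B})$ be a definable family of subsets of $X$, indexed by tuples $c$ and balls $B$. There is an $N$ such that, for every $c$, the set of balls $B$ that are split by $Y_{c,B}$ is $N$-thin.
\end{lemma}

\begin{proof}
Fix $c$. Call $B$ \emph{marked} if $Y_{c,B}$ splits it, and let $\cT$ be the set of balls that contain a marked ball. For $B\in\cT$, let $Z_B$ be the union of the sets $B'\cap Y_{c,B'}$, where $B'$ runs over the maximal marked subballs of $B$. Then $Z_B$ is a non-empty proper subset of $B$.

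The minimal members of $\cT$ are pairwise disjoint, so all of them are split by the union of their sets $Z_B$. Hence they form a thin set, uniformly in $c$. Every member of $\cT$ contains a minimal member or an end. By Lemma \ref{lem:basic}(a), it therefore suffices to show that the set of ends contains no ball. Suppose, to the contrary, that all subballs of some ball $B_0$ belong to $\cT$.

Choose $k\geq2$ so large that each $Z_B$ splits fewer than $2^k$ balls of depth $k$ in $B$. If it splits any of them, replace $Z_B$ by the union of those it splits. Now each $Z_B$ is a non-empty proper union of balls of depth $k$ in $B$. Put $Z_B^1=Z_B$, and let $Z_B^{j+1}$ be the union of the $Z_{B'}$ over the balls $B'\subseteq Z_B^j$ of depth $jk$ in $B$.

Give $X$ the probability measure which divides the mass of each ball equally among its children. The relative measure of $Z_B^j$ in $B$ is at most $(1-Q^{-k})^j$. Fix $j$ such that this is at most $1/(16m)$, where $m=jk$. The definable set
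\[
E=B_0\setminus\bigcup_{B\subseteq B_0}Z_B^j
\]
contains no ball. We obtain a contradiction by showing that it is infinite.

Measure depths from $B_0$. Let $\phi_i(x)$ be the number of balls $B$ of depth in $[im,(i+1)m)$ such that $x\in Z_B^j$, and put $\phi_{-1}=0$. Then $\phi_i$ is constant on balls of depth $(i+2)m$, and has mean at most $1/16$ on each ball of depth $im$. Call a ball $D$ of depth $im$ \emph{good} if $\phi_l$ vanishes on $D$ for $l<i-1$, and $\phi_{i-1}$ has mean at most $1/4$ on $D$. The ball $B_0$ is good.

Let $D$ be good of depth $im$, and consider its subballs of depth $(i+1)m$. By Markov's inequality, those on which $\phi_{i-1}\neq0$ fill at most a quarter of $D$. So do those on which the mean of $\phi_i$ exceeds $1/4$. The others are good. Each fills at most $2^{-m}\leq1/4$ of $D$, so there are at least two of them. Thus there are infinitely many descending chains of good balls, and each shrinks to a point of $E$.
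\end{proof}

Fix an elementary extension $X^*$, saturated in a cardinal larger than the sizes of $X$ and of the language. Points and balls of $X$ are called \emph{standard}, and $Y^*$ denotes the extension of a definable set $Y$. The word definable will still refer to standard parameters. A set is \emph{$c$-definable} if the finite tuple $c$ of points and balls of $X^*$ is allowed as well, and \emph{internal} if it is $c$-definable for some $c$. The integers $N,k,j$ are always standard.

Write $B'\ll B$ if $B'$ is a subball of $B$ which does not have finite depth, or if $B'$ consists of one point of the ball $B$. Put $B^\infty=\bigcup_kB^{(k)}$. For $x,y\in B^\infty$, write $x\approx_By$ if $[x,y]\ll B^{(k)}$ for some $k$. The \emph{tangent space} at $B$ is
\[
V(B)=B^\infty/\approx_B.
\]
A bar denotes images in this quotient. We give $V(B)$ the topology generated by the sets $\overline C$, where $C$ is a ball at finite distance from $B$ in the tree. These sets are compact by saturation, and $V(C)=V(B)$ for such $C$. Saturation also gives two facts that we use without comment. An internal union of classes is a finite union of such balls $C$. An internal map between products of such balls that respects the classes induces a continuous map.

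For $B=X^*$ the tangent space is $X$. In this case we write $\approx$ for the equivalence relation and $\st$ for the quotient map.

\begin{definition}
A ball of $X^*$ is \emph{$c$-special} if it belongs to a $c$-definable thin set, and \emph{$c$-generic} otherwise. We omit $c$ when it is empty.
\end{definition}

A ball split by a $c$-definable set is $c$-special. So is a $c$-definable ball, and so is a ball containing a standard point. Ancestors and children of $c$-special balls are $c$-special.

\begin{lemma}\label{lem:generic}
\leavevmode
\begin{enumerate}
\item[(a)] If $B$ is $c$-generic, then no $cB$-definable set splits $B$, and every ball $B'\ll B$ is $cB$-generic.
\item[(b)] If $C$ is $c$-special and $B$ is $cC$-special, then $B$ is $c$-special.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (a) is Lemma \ref{lem:split}, transferred to $X^*$. Suppose that $B'\ll B$ lies in a $cB$-definable thin set, which we may take closed under ancestors. For large $k$, the union of its members of depth $k$ in $B$ splits $B$. This contradicts the first claim.

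For (b), choose a $c$-definable $N$-thin set $\cC\ni C$ and a $c$-definable family $(\cT_{C'})_{C'\in\cC}$ of $N$-thin sets, closed under ancestors, with $B\in\cT_C$. Replace each $C'$ by its $N$-th ancestor, and merge the boundedly many sets $\cT_{C'}$ that receive the same index. Now $\cC$ has at most $N$ pairwise disjoint members, and all $\cT_{C'}$ are $N'$-thin for some $N'$. Fix $k$ with $2^k>NN'Q^{N'}$.

For a ball $D$, consider those $C'\in\cC$ for which $\cT_{C'}$ has a member of depth $k$ in $D$. If there are any, then by transfer there are maximal ones, and there are at most $N$ of these. Let $Y_D$ be the union of the balls of depth $k$ in $D$ that belong to $\cT_{C'}$ for such a maximal $C'$. The set $Y_D$ is $cD$-definable and splits $D$, so $D$ is $c$-special by (a). If $B$ is not standard, this applies to $D=B^{(k)}$. In either case $B$ is $c$-special.
\end{proof}

For a non-standard point $x$ and $k\geq1$, let $C_k(x)$ be the ball of depth $k$ in $[\st x,x]$ that contains $x$. It is special, and it contains no standard point.

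\begin{lemma}\label{lem:near}
Let $x$ be non-standard.
\begin{enumerate}
\item[(a)] If $k>N$, then $C_k(x)$ belongs to no definable $N$-thin set.
\item[(b)] If $D$ is a special ball, then every $D$-definable set containing $x$ contains some $C_k(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points witnessing that a definable set is $N$-thin can be chosen standard. This proves (a). It also shows that every ball $B\ll[\st x,x]$ containing $x$ is generic. By Lemma \ref{lem:generic}(b), a $D$-definable set splits none of these balls, and (b) follows by saturation.
\end{proof}

The next two lemmas control limits as $x$ tends to a point.

\begin{lemma}\label{lem:thinlimit}
Let $(\cT_x)_{x\in X}$ be a definable family of $N$-thin sets, and let $a\in X$. The balls that belong to $\cT_x$ for points $x\neq a$ arbitrarily close to $a$ form a thin set.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:near}(a) there is a $k$ such that no set $\{x : B\in\cT_x\}$, with $B$ standard, splits a ball of the form $C_k(x)$. For a ball $C$ put $\cT_C=\bigcap_{x\in C}\cT_x$. Let $\cT$ be the union of the $\cT_C$ over all $C$ with $a\in C^{(k)}$. Every member of $\cT^*$ is special by Lemma \ref{lem:generic}(b), so $\cT$ is thin by saturation. If $B$ is as in the statement, then $B\in\cT_x$ for some non-standard $x\approx a$. Hence $B\in\cT_{C_k(x)}$, and so $B\in\cT$.
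\end{proof}

\begin{lemma}\label{lem:limit}
Let $(Z_{c,x})$ be a definable family of subsets of $X$, and let $x_0$ be non-standard.
\begin{enumerate}
\item[(a)] There is a $k$ such that $\st(Z_{c,x})=\st(Z_{c,x_0})$ for all standard $c$ and all $x\in C_k(x_0)$.
\item[(b)] There is a definable family of finite sets $(E_c)$ such that $\st(Z_{c,x_0})\subseteq E_c$ whenever $c$ is standard and $Z_{c,x_0}$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
A point lies in $\st(Z_{c,x})$ exactly when $Z_{c,x}$ meets every standard ball around it. So (a) follows from Lemma \ref{lem:near}(a), applied to the balls split by the sets $\{x : Z_{c,x}\cap B\neq\emptyset\}$.

For (b), let $\cT_{c,x}$ be the set of balls meeting $Z_{c,x}$ if the latter is finite, and let it be empty otherwise. For each $c$, Lemma \ref{lem:thinlimit} with $a=\st x_0$ describes a thin set, uniformly definable in $c$. Take $E_c$ to be its set of ends.
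\end{proof}

\subsection{Proof of the Monotonicity Theorem}\label{sec:mono}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
Let $c$ be a tuple from $X^*$ and put $g=g_c$. Let $B$ be a $c$-generic ball in the domain of $g$, on which $g$ is not constant. Let $D$ be the hull of $g(B)$.

By Lemma \ref{lem:basic}(e), the balls split by an infinite fiber of $g$ form a $c$-definable thin set. So $B$ meets no infinite fiber, and the fibers of $g$ in $B$ have bounded size.

The preimage of some child of $D$ splits $B$. By Lemma \ref{lem:generic}(b), it follows that $B$ is $cD$-special, and then that $D$ is $c$-generic. Let $B_1$ be a child of $B$. A ball split by $g(B_1)$ is $cB_1$-special, hence $cD$-special. By Lemma \ref{lem:generic}(a), it cannot have infinite depth in $D$. By saturation, condition (i) of Definition \ref{def:mono} holds at $B$ for all large $N$.

The children of $D$ are $cB$-special, while the balls of infinite depth in $B$ are $cB$-generic. So none of the latter is split by the preimage of a child of $D$. By saturation, condition (ii) holds at $B$ for all large $N$.

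Now let $c$ and $B$ vary. By saturation, there are a single $N$ and a definable family of $N$-thin sets $\cT_c$ such that, for each $B\notin\cT_c$ in the domain of $g_c$, either $g_c$ is constant on $B$, or its fibers in $B$ have at most $N$ points and (i), (ii) hold at $B$. We may take $\cT_c$ closed under ancestors. Then $g_c$ is $N$-monotone on every ball of its domain outside $\cT_c$.
\end{proof}

We will use the theorem through its effect on tangent spaces.

\begin{definition}
Let $g$ be an internal function. We say that $g$ \emph{reduces well} on a ball $B$ if its fibers in $B$ are finite and it maps each $\approx_B$-class in $B$ \emph{onto} a $\approx_D$-class, where $D$ is the hull of $g(B)$. The induced map $\overline g:\overline B\to\overline D$ is its \emph{reduction}.

We say that $g$ is \emph{regular} if it is injective and, for all $x,y,z$ in its domain with $x\neq z$,
\[
[x,y]\ll[x,z]\iff[g(x),g(y)]\ll[g(x),g(z)].
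\]
\end{definition}

Composites and inverses of regular maps are regular.

\begin{lemma}\label{lem:reduce}
\leavevmode
\begin{enumerate}
\item[(a)] A non-constant internal function which is $N$-monotone on $B$ reduces well on $B$. If it is injective, it is regular on $B$.
\item[(b)] If $g$ reduces well, then $\overline g$ is continuous and open, and is injective on some non-empty open set. Any bound on the size of the fibers of $g$ also holds for $\overline g$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (b). The image of a ball of finite depth is an internal union of classes, so $\overline g$ is open. If $m$ classes have the same image, each point of that image has at least $m$ preimages. Thus the fibers of $\overline g$ are bounded as claimed. Take a fiber of maximal size, and disjoint open neighbourhoods $U_1,\dots,U_m$ of its points. Then $\overline g$ is injective on $U_1\cap\overline g^{-1}(\bigcap_i\overline g(U_i))$.

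For (a), iterating (ii) shows that a ball of depth $jN$ in $B$ is mapped into a ball of depth $j$ in $D$. So classes are mapped into classes. Iterating (i) shows that a ball of depth $j\geq1$ is mapped onto a union of balls of depth $jN$. So if $y\approx_Dg(x)$, then $y$ has a preimage in every ball of finite depth around $x$, and hence in the class of $x$.

If $g$ is injective, apply this to the ball $B'=[x,z]$, and let $D'$ be the hull of its image. We find that $y\approx_{B'}x$ if and only if $g(y)\approx_{D'}g(x)$. Taking $y=z$ shows that $[g(x),g(z)]$ has finite depth in $D'$, and regularity follows.
\end{proof}

\begin{corollary}\label{cor:box}
Every definable function on a box has a subbox on which it is continuous and, in each variable separately, either constant or open and injective.
\end{corollary}

\begin{proof}
For one variable, use Theorem \ref{thm:mono} and Lemma \ref{lem:reduce} on a standard ball, where the function equals its reduction. For several variables, use Lemma \ref{lem:basic}(c), and then Lemma \ref{lem:basic}(b) for each variable in turn.
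\end{proof}

In particular, if all points are trivial, then every definable function depends locally on at most one variable, on a dense open set.

\subsection{Construction of a group}\label{sec:group}

For a function $f(s,x)$ we write $f_s(x)=f(s,x)$. We first isolate the passage from a family of maps to a group.

\begin{lemma}\label{lem:localgroup}
Let $S$ be a ball, $e\in S$, and let $v_0$ be a point of a topological space $V$. Let $\phi$ be a continuous $V$-valued map defined near $(e,v_0)$ in $S\times V$. Assume that $\phi_e$ is the identity, that each $\phi_s$ is injective, and that $\theta(s)=\phi_s(v_0)$ maps a neighbourhood of $e$ homeomorphically onto a neighbourhood of $v_0$. For $s,t$ near $e$, define $s*t$ by
\[
\theta(s*t)=\phi_s(\theta(t)).
\]
If $*$ is algebraic and $\phi_{s*t}(v)=\phi_s(\phi_t(v))$ for all $(s,t,v)$ near $(e,e,v_0)$, then $S$ contains a definable abelian group.
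\end{lemma}

\begin{proof}
Near $e$, the operation $*$ is left cancellative and has neutral element $e$. It is associative there, since
\[
\theta((r*s)*t)=\phi_r(\phi_s(\theta(t)))=\theta(r*(s*t)).
\]
For a small ball $P\ni e$, the set $H=\{s\in P : s*P\subseteq P\}$ is therefore a clopen monoid. By left cancellation, its only idempotent is $e$. Hence $e$ lies in the closure of the positive powers of each element, and by compactness each element is invertible. So $H$ is a compact group.

By Lemma \ref{lem:basic}(d), its multiplication is definable on a box $P_1\times P_2\subseteq H^2$. Choose $a_i\in P_i$ and an open subgroup $H'$ with $a_1H'\subseteq P_1$ and $H'a_2\subseteq P_2$. Transport the group law of $H'$ to $G=a_1H'a_2$. The product of $a_1ha_2$ and $a_1h'a_2$ is then $(a_1h)*(h'a_2)$. The bijections $a_1h\mapsto a_1ha_2$ and $h'a_2\mapsto a_1h'a_2$ are definable, so $G$ is a definable group.

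An infinite definable subgroup of $G$ is open. By Theorem \ref{thm:zel}, the definable set of elements with open centralizer is thus infinite, and so contains a ball. It is covered by the centralizers of the countably many open subgroups. By Lemma \ref{lem:basic}(b), some open subgroup has open centralizer. Its center is an open abelian subgroup of $G$.
\end{proof}

\begin{definition}
Let $S$ be a ball and $U$ a neighbourhood of $a$. A definable function $f:S\times U\to X$ is a \emph{pencil at $a$} if $f(s,a)$ is independent of $s$, but there are no ball $S'\subseteq S$ and neighbourhood $U'$ of $a$ such that $f(s,x)$ is independent of $s$ on $S'\times U'$.
\end{definition}

\begin{lemma}\label{lem:prepare}
Let $f$ be a pencil at $a$. After shrinking $S$, the function $f(\cdot,x)$ is constant or reduces well on $S^*$ for every $x\approx a$. Moreover, for some non-standard $x_0\approx a$, it reduces well and its reduction is injective.
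\end{lemma}

\begin{proof}
By Theorem \ref{thm:mono} and Lemma \ref{lem:thinlimit}, we can shrink $S$ so that $f(\cdot,x)$ is $N$-monotone on $S$ for all $x$ near $a$. Since $f$ is a pencil, $f(\cdot,x_0)$ is non-constant for some non-standard $x_0\approx a$. Now shrink $S$ again, using Lemma \ref{lem:reduce}.
\end{proof}

\begin{proposition}\label{prop:pencil}
Let $f:S\times U\to X$ be a pencil at $a$ such that each $f_s$ is a continuous open injection fixing $a$. Then $S$ contains a definable abelian group.
\end{proposition}

\begin{proof}
Choose $S$ and $x_0$ as in Lemma \ref{lem:prepare}, and fix $e\in S$. Replacing $f_s$ by $f_s\circ f_e^{-1}$ and $x_0$ by $f_e(x_0)$, we may assume that $f_e$ is the identity. When $f(\cdot,x)$ is not constant, let $\delta(x)$ be the hull of its image. Put $D=\delta(x_0)$, so that $x_0\in D$.

The set $f(S^*,x_0)$ is a union of $\approx_D$-classes. It contains $x_0$ but not $a$. Therefore
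\begin{equation}\label{eq:scale}
[a,x_0]\not\ll D.
\end{equation}
We claim that $\delta$ is constant on a ball $C\ni x_0$ of finite depth in $D$. If $D$ is generic, then $\delta^{-1}(D)$ contains $D$ by Lemma \ref{lem:generic}(a). If $D$ is special, then $\delta^{-1}(D)$ contains some $C_k(x_0)$ by Lemma \ref{lem:near}(b), and the claim follows from \eqref{eq:scale}.

By \eqref{eq:scale} we may also assume that $C\subseteq C_k(x_0)$, for any prescribed $k$. In particular, by Theorem \ref{thm:mono} and Lemma \ref{lem:near}(a), we may assume that $f_s$ is $N$-monotone on $C$ for all standard $s$. If $s\in S$, $s'\approx s$, and $x,x'\in C$ satisfy $x'\approx_Dx$, then
\begin{equation}\label{eq:joint}
f(s',x')\approx_Df(s,x')\approx_Df(s,x).
\end{equation}
The first relation holds because $\delta(x')=D$. The second holds because $f_s$ is $N$-monotone on $C$ with values in $D$. So $f$ induces a continuous map $\phi:S\times\overline C\to\overline D$.

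We check the hypotheses of Lemma \ref{lem:localgroup}, with $v_0=\overline{x_0}$. The map $\phi_e$ is the identity, and $\theta=\phi(\cdot,v_0)$ is an open injection by the choice of $x_0$. For $s$ near $e$, the map $\phi_s$ is non-constant by continuity. Then the hull of $f_s(C)$ has finite depth in $D$, and $\phi_s$ is injective by Lemma \ref{lem:reduce}. Finally, put
\[
Z_{s,t,x}=\{u\in S : f_u(x)=f_s(f_t(x))\}.
\]
Let $s,t$ be standard and suppose that $x$ and $f_t(x)$ lie in $C$. Since $f(\cdot,x)$ maps classes onto classes,
\[
\st(Z_{s,t,x})=\{u\in S : \phi_u(\overline x)=\phi_s(\phi_t(\overline x))\}.
\]
For $x=x_0$ and $s,t$ near $e$, this set is $\{s*t\}$, and $Z_{s,t,x_0}$ is finite. By Lemma \ref{lem:limit}, the operation $*$ is algebraic, and $\phi_{s*t}=\phi_s\circ\phi_t$ on a fixed neighbourhood of $v_0$.
\end{proof}

\begin{proposition}\label{prop:group}
Every non-trivial point is the zero of a definable abelian group.
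\end{proposition}

\begin{proof}
Let $F:S\times U\to X$ witness that $a$ is non-trivial. For any $s\in S$, the maps $F(\cdot,a)$ and $F(s,\cdot)$ give a definable homeomorphism between neighbourhoods of $s$ and of $a$, sending $s$ to $a$. So it suffices to find a definable abelian group somewhere in $S$.

Fix $e\in S$. Replacing $F_s$ by $F_e^{-1}F_s$ and shrinking both balls, we may assume that $F_e$ is the identity. For $s,t$ near $e$, define $m(s,t)\in S$ by $F_{m(s,t)}(a)=F_sF_t(a)$. The function $m$ is definable and continuous, and is open and injective in each variable. The maps
\[
h_{s,t}=F_{m(s,t)}^{-1}F_sF_t
\]
are homeomorphisms between neighbourhoods of $a$, and they fix $a$. By Lemma \ref{lem:basic}(b), they are defined on a common neighbourhood for all $(s,t)$ in some box.

If fixing one of $s,t$ and restricting the other to a subball ever gives a pencil, we apply Proposition \ref{prop:pencil}. Otherwise, two applications of Lemma \ref{lem:basic}(b) give a smaller box and a neighbourhood of $a$ on which $h_{s,t}$ is a single map $h$. There we have $F_sF_t=F_{m(s,t)}h$.

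Fix $(s_0,t_0)$ in this box, and put $u_0=m(s_0,t_0)$, $v_0=F_{u_0}(a)$ and $\phi_u=F_uF_{u_0}^{-1}$. For $(s,t)$ near $(s_0,t_0)$, on a fixed neighbourhood of $v_0$,
\[
\phi_{m(s,t)}=F_sF_tF_{t_0}^{-1}F_{s_0}^{-1},
\qquad\text{and hence}\qquad
\phi_{m(s,t_0)}\phi_{m(s_0,t)}=\phi_{m(s,t)}.
\]
Both $m(s,t_0)$ and $m(s_0,t)$ range over neighbourhoods of $u_0$. So Lemma \ref{lem:localgroup} applies at $u_0$, with a definable operation $*$.
\end{proof}

\subsection{Construction of a field}\label{sec:field}

Let $G$ be a definable abelian group. We may replace $G$ by a coset $u+H$ of an open subgroup, with $u$ as its new zero. This does not affect linearity.

\begin{lemma}\label{lem:tangent}
After such a replacement, all translations of $G^*$ are regular. Moreover, for every ball $B\ll X^*$ containing $0$, the set $B^\infty$ is a subgroup of $G^*$ and $\approx_B$ is a congruence on it. Thus $V(B)$ is a locally compact abelian group.
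\end{lemma}

\begin{proof}
By Theorem \ref{thm:mono} and Lemma \ref{lem:basic}(b), there is a box $P\times U\subseteq G^2$ such that all translations by elements of $P$ are $N$-monotone on $U$. Choose $(c,u)\in P\times U$ and an open subgroup $H$ with $c+H\subseteq P$ and $u+H\subseteq U$. On $u+H^*$, translation by $t\in H^*$ is translation by $c+t$ followed by the inverse of translation by $c$. It is therefore regular. Replace $G$ by $u+H$.

Negation is regular near some standard point $w$. Since $-x=-(x+w)+w$, it is also regular near $0$. After shrinking $G$, it is regular on $G^*$.

Write $y\prec x$ for $[0,y]\ll[0,x]$, and $y\preceq x$ for the negation of $x\prec y$. By regularity, $-x\prec x$ is equivalent to $x\prec-x$, so neither holds. Translation by $x$ sends $0,-x,y$ to $x,0,x+y$. For $x\neq0$ this gives
\[
y\prec x\iff[x,x+y]\ll[0,x],\qquad
x\prec y\iff[0,x]\ll[x,x+y].
\]
By the second equivalence, $y\preceq x$ implies $x+y\preceq x$. So $B^\infty$ and the $\approx_B$-class of $0$ are subgroups. By the first equivalence, the other classes are the cosets of the class of $0$.
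\end{proof}

\begin{lemma}\label{lem:cocycle}
If $G$ is not linear, there are a continuous pencil $g:S\times U\to G$ at $0$, with $S\subseteq G$, and an $\epsilon\in\{0,1\}$, such that
\begin{equation}\label{eq:cocycle}
g(s,x+y)=g(s,x)+g(s+\epsilon x,y)
\end{equation}
for all $s\in S$ and all $x,y$ near $0$.
\end{lemma}

\begin{proof}
Suppose there is no such pencil. Let $F$ be a definable $G$-valued function on a box in $G^n$. We show that it is locally affine on a subbox. We may assume that it is continuous. Let $\Delta_j(c,x)$ be the change in $F(c)$ when $x$ is added to the coordinate $c_j$.

As a function of $(c_j,x)$, with the other coordinates fixed, $\Delta_j$ satisfies \eqref{eq:cocycle} with $\epsilon=1$. So it is not a pencil. By Lemma \ref{lem:basic}(b), we can shrink the box so that $\Delta_j(c,x)$ is independent of $c_j$, for all $x$ in a fixed neighbourhood of $0$. Then $\Delta_j$ is additive in $x$ near $0$.

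As a function of $(c_i,x)$ with $i\neq j$, it now satisfies \eqref{eq:cocycle} with $\epsilon=0$. In the same way we make it independent of $c_i$. After doing this for all $i$ and $j$, we have $F(c+x)-F(c)=\sum_j\Delta_j(x_j)$ for small $x\in G^n$, with each $\Delta_j$ additive.
\end{proof}

\begin{proposition}\label{prop:field}
If $G$ is not linear, it contains a definable ring isomorphic to $\cO_K$ for some $p$-adic field $K$.
\end{proposition}

\begin{proof}
Normalize $G$ as in Lemma \ref{lem:tangent}. Take $g$ from Lemma \ref{lem:cocycle}, and choose $S$ and $x_0$ as in Lemma \ref{lem:prepare}. Fix distinct $e,r\in S$, and put
\[
\gamma(s,x)=g(s,x)-g(e,x).
\]
The conclusions of Lemma \ref{lem:prepare} also hold for $\gamma$. Indeed, let $Y$ be an internal set with hull $B$, and let $y\in Y$. Then $y'\approx_By$ if and only if $[y,y']\ll[y,z]$ for some $z\in Y$, and translations preserve this condition.

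When $\gamma(\cdot,x)$ is not zero, let $\delta(x)$ be the hull of its image. It contains $0$. For $x\approx0$ we have $\delta(x)\ll X^*$, by continuity of $g$. Put
\[
D=\delta(x_0),\qquad W=V(D),\qquad V=V([0,x_0]),\qquad v_0=\overline{x_0}\in V.
\]

\emph{Step 1: the derivatives.} Let $A$ be the set of all $x\approx0$ with $\gamma(S^*,x)\subseteq D^\infty$. For $x\in A$, the function $\gamma(\cdot,x)$ induces a continuous map $\theta_x:S\to W$. This map is zero unless $\delta(x)$ is at finite distance from $D$, in which case it is open with finite fibers. The map $\theta=\theta_{x_0}$ is a homeomorphism onto a neighbourhood of $0=\theta(e)$. By \eqref{eq:cocycle},
\[
\gamma(s,x+y)=\gamma(s,x)+\gamma(s+\epsilon x,y)-\gamma(e+\epsilon x,y).
\]
Since $s+\epsilon x\approx s$, it follows that $A$ is a subgroup of $G^*$ and that $\theta_{x+y}=\theta_x+\theta_y$.

The ball $D$ is special. By Lemma \ref{lem:near} and Theorem \ref{thm:mono}, there is a ball $C=C_k(x_0)$ on which $\delta$ is constant, and on which $\gamma(s,\cdot)$ is $N$-monotone for every standard $s$. In particular $C\subseteq A$. Just as in \eqref{eq:joint}, $\gamma$ induces a continuous map $S\times\overline C\to W$.

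If $y$ lies in the class of $0$ in $V$, then $x_0+y\in C$ and $\theta_y=\theta_{x_0+y}-\theta_{x_0}=0$. So on the open subgroup of $V$ generated by $\overline C$ we have homomorphisms to $W$ given by
\[
L_s(\overline x)=\theta_x(s),\qquad s\in S.
\]
The map $(s,v)\mapsto L_s(v)$ is continuous, and $L_s(v_0)=\theta(s)$.

\emph{Step 2: the product.} Put $\kappa=\gamma(r,\cdot)$. If $z\in D^\infty$ has non-zero class in $W$, the balls $C_l(z)$ are at finite distance from $D$. So Lemma \ref{lem:near}(b) gives the following.
\begin{itemize}
\item[$(*)$] If $B$ is a special ball and $z\in\kappa(B)\cap D^\infty$ has non-zero class, then $\kappa(B)$ contains a ball around $z$ at finite distance from $D$.
\end{itemize}
Apply this to $B=C$ and $z=\kappa(x_0)$, whose class is $\theta(r)\neq0$. We find that the hull of $\kappa(C)$ has finite depth in $D$. By Lemma \ref{lem:reduce}, $L_r$ is open with finite fibers on $\overline C$. Hence it restricts to an isomorphism from a compact open subgroup $V_0$ of $V$ onto a compact open subgroup $W_0$ of $W$. Write $L_r^{-1}$ for the inverse of this restriction, and define
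\[
\alpha\beta=L_s(L_r^{-1}\beta)\qquad\text{for }\alpha=\theta(s)\text{ and }\beta\in W_0.
\]
This product is continuous, and additive in $\beta$. If $\beta\neq0$, then
\begin{equation}\label{eq:nondeg}
\alpha\mapsto\alpha\beta\quad\text{is open and has finite fibers.}
\end{equation}
Indeed, this map is $\theta_y\circ\theta^{-1}$, where $\overline y=L_r^{-1}\beta$, and $\theta_y(r)=\beta\neq0$.

\emph{Step 3: the ring axioms.} Let $B_j(x)$ be the ball of depth $j$ in $[0,x]$ containing $0$. This is the same special ball $B_j$ for all $x\in C$. Fix $j$ with $\overline{B_j}\subseteq V_0$, and consider the definable families
\begin{align*}
Z^+_{s,t,x}&=\{u\in S : \gamma(u,x)=\gamma(s,x)+\gamma(t,x)\},\\
Z^\times_{s,t,x}&=\{u\in S : \exists y\in B_j(x)\ [\kappa(y)=\gamma(t,x)\text{ and }\gamma(s,y)=\gamma(u,x)]\}.
\end{align*}
Choose $C'=C_{k'}(x_0)\subseteq C$ as in Lemma \ref{lem:limit}(a), for both families. Let $\alpha=\theta(s)$ and $\beta=\theta(t)$ be close to $0$.

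Suppose that $\theta(u)=\alpha+\beta$. Since $\gamma(\cdot,x_0)$ reduces well, $Z^+_{s,t,x_0}$ is finite and its standard part contains $u$. So $u\in\st(Z^+_{s,t,x})$ for all $x\in C'$. This gives $L_u=L_s+L_t$ on $\overline{C'}$, and hence on the neighbourhood $\overline{C'}-v_0$ of $0$. Thus
\[
(\alpha+\beta)\zeta=\alpha\zeta+\beta\zeta
\]
for all $\zeta$ in a fixed neighbourhood of $0$.

Next suppose that $\theta(u)=\alpha\beta$, where $0\neq\beta\in L_r(\overline{B_j})$. By $(*)$, there is a $y\in B_j$ with $\kappa(y)=\gamma(t,x_0)$. There are only finitely many such $y$, because $\gamma(t,x_0)$ is non-standard and the infinite fibers of $\kappa$ lie over standard points, by Lemma \ref{lem:basic}(e). The class of $\gamma(s,y)$ is $\alpha\beta$. So $Z^\times_{s,t,x_0}$ is finite and its standard part contains $u$.

It follows that $u\in\st(Z^\times_{s,t,x})$ for all $x\in C'$. Thus for $v\in\overline{C'}$ there is a $v'\in V_0$ with $L_r(v')=L_t(v)$ and $L_s(v')=L_u(v)$. In other words,
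\[
L_t(v)\in W_0\qquad\text{and}\qquad L_u(v)=\alpha\,L_t(v).
\]
By additivity, this also holds for $v\in\overline{C'}-v_0$. Taking $v=L_r^{-1}\zeta$, we obtain
\[
(\alpha\beta)\zeta=\alpha(\beta\zeta)
\]
for all $\zeta$ in a fixed neighbourhood of $0$. For $\beta=0$ this is trivial.

Let $R_0$ be a compact open subgroup of $W$, so small that these identities hold for its elements. Then $R=\{\alpha\in R_0 : \alpha R_0\subseteq R_0\}$ is an infinite compact ring, possibly without unit, and is open in $W$. It has no zero divisors. For if $\alpha\beta=0$ with $\alpha,\beta\neq0$, then $R\alpha$ is infinite by \eqref{eq:nondeg} and is annihilated by $\beta$, contradicting \eqref{eq:nondeg}.

\emph{Step 4: definability.} Identify $R$ with a clopen subset of $S$ by means of $\theta$. Lemma \ref{lem:limit}(b), applied to $Z^+$ and $Z^\times$, shows that both ring operations are algebraic. So every box in $R^2$ has a subbox on which they are definable.

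Call $\rho,\rho'\in R$ \emph{linked} if the map $\rho+\alpha\mapsto\rho'+\alpha$ is definable for $\alpha$ near $0$. This is an equivalence relation. If addition is definable on $P_1\times P_2$ and $\rho_i\in P_i$, then $\rho_1$, $\rho_1+\rho_2$ and $\rho_2$ are linked. Since every box contains such a box, one equivalence class contains a dense open set $\Omega$.

Fix $\rho\in\Omega$, and from now on represent $\alpha\in R$ by the point of $S$ that represented $\rho+\alpha$. Addition is now definable near $(0,0)$, since it can be computed from $(\rho_1+\alpha)+(\rho_2+\beta)$ in one of the boxes above. By \eqref{eq:nondeg}, we can choose $\sigma_1,\sigma_2\in\Omega$ with $\sigma_1\sigma_2\in\Omega$, such that multiplication was definable near $(\sigma_1,\sigma_2)$. Then
\[
(\alpha,\beta)\mapsto(\sigma_1+\alpha)(\sigma_2+\beta)-\sigma_1\sigma_2
\]
is now definable near $(0,0)$. Subtracting its values at $(\alpha,0)$ and $(0,\beta)$ gives $\alpha\beta$. After replacing $R$ by a small open ideal, we have a definable ring.

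\emph{Step 5: the field.} A ring without zero divisors has at most one non-zero idempotent, and we shrink $R$ so that it has none. Then $0$ lies in the closure of the powers of each $\beta\in R$. Since there are arbitrarily small open ideals, $\beta^n\to0$.

If $\beta\neq0$, its centralizer contains its infinitely many powers. So the centralizer is open, and contains a non-zero ideal $I$. For $\alpha\in R$ and $0\neq\iota\in I$ we get $\beta\alpha\iota=\alpha\iota\beta=\alpha\beta\iota$. Thus $R$ is commutative.

Let $K$ be its field of fractions, with the group topology for which $R$ is an open additive subgroup. For $\beta\neq0$ and an open ideal $I$, the subgroup $\beta I$ is infinite and definable, hence open. It follows that multiplication is continuous on $K$. Inversion is continuous as well, because $(1-\alpha)^{-1}-1=\sum_{n\geq1}\alpha^n\in I$ for $\alpha\in I$. So Theorem \ref{thm:local} applies to $K$.

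If $K$ had characteristic $p$, then $\{\alpha^p : \alpha\in R\}$ would be an infinite definable set with empty interior. Therefore $K$ is a $p$-adic field. Let $\pi$ be a uniformizer and choose $l$ with $\pi^l\cO_K\subseteq R$. This set is clopen. With the definable product $\pi^{-l}\alpha\beta$, it is a ring isomorphic to $\cO_K$.
\end{proof}

\subsection{The Trichotomy Theorem and its consequences}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $a$ be non-trivial. By Proposition \ref{prop:group}, it is the zero of a definable abelian group $G$. If $G$ is linear, (2) holds. Otherwise $G$ contains a definable copy of $\cO_K$ by Proposition \ref{prop:field}, and a translation of $G$ moves its zero to $a$. Then (3) holds.

Each of (2) and (3) clearly excludes (1). To see that they exclude each other, we use the following observation.
\begin{itemize}
\item[$(\dagger)$] Let $f(c_1,c_2,x)$ be locally affine at a point of $G^3$, and open in $c_1$. Then two distinct pairs $(c_1,c_2)$ give functions of $x$ that agree on a ball.
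\end{itemize}
Indeed, a small change in $c_2$ can be cancelled by a change in $c_1$, for all nearby $x$ at once. If both (2) and (3) held, the function $c_1x+c_2$, computed in the ring, would be locally affine for $G$ at some point with $x\neq0$. This contradicts $(\dagger)$.

It remains to prove the last assertion. Let $\cO\cong\cO_K$ be a definable ring. Each coset $u+\pi^l\cO$ carries a definably isomorphic copy of $\cO$. So by Lemma \ref{lem:tangent} we may assume that the translations of $\cO^*$ are regular. By Theorem \ref{thm:mono} and Lemmas \ref{lem:thinlimit} and \ref{lem:reduce}, there is a standard ball on which $s\mapsto sx$ is regular for all non-zero $x\approx0$. Composing with translations, we get the same on $\pi^j\cO^*$ for some $j$.

We claim that for $z\neq0$, we have $[0,y]\ll[0,z]$ if and only if $y/z$ is infinitesimal. This is clear unless $y\approx z\approx0$. In that case write $y=sx$ and $z=s'x$, with $x\approx0$ and $\max(|s|,|s'|)=|\pi|^j$. The claim holds for $s,s'$, and hence for $y,z$ by regularity. Translating, we see that the relation $[x,y]\ll[x,z]$ on $\cO^*$ is the same for the two metrics.

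By saturation, the minimality condition is equivalent to the following statement. For each internal set $Y$ there is a finite non-empty set $\Sigma$ such that $x\in Y\Leftrightarrow y\in Y$ whenever $[x,y]\ll[x,\sigma]$ for all $\sigma\in\Sigma$. For $x,y\in\cO^*$, a point $\sigma\notin\cO^*$ only imposes $x\approx y$, so we can take $\Sigma\subseteq\cO^*$. The statement therefore holds for the metric of $K$. Betweenness for that metric is definable in the ring.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
In case (3), take $f_c(x)=c_1x+c_2$. Conversely, let $f(c_1,c_2,x)=f_c(x)$ be such a family, and shrink its domain as in Corollary \ref{cor:box}. The function cannot be constant in $c_1$ or in $c_2$, so it is open and injective in both. Fix a point $(c_1,c_2,x)$ of the box. Then $c_1$ is non-trivial.

The partial maps of $f$ give definable homeomorphisms between neighbourhoods of $c_1$, $c_2$ and $f(c_1,c_2,x)$, and also of $x$ if $f$ depends on it. If (2) held at $c_1$, we could thus regard $f$ as a function on an open subset of $G^3$, with values in a linear group $G$. By $(\dagger)$, two members of the family would agree on a ball. So (3) holds at $c_1$.
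\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
For (a), suppose that $G$ is not linear. The ring $R$ in the proof of Proposition \ref{prop:field} has characteristic zero, and its additive group is a subquotient of $G^*$. So $G$ does not have finite exponent.

For (b), the reduct is $u$-minimal. If $(\Z_p,+)$ is not linear, there is a definable ring $\cO\cong\cO_K$. Its field of fractions is a semi-algebraic field of dimension one. By a theorem of Pillay \cite{P}, every infinite field definable in $\Q_p$ is definably isomorphic to a finite extension of $\Q_p$. Here that extension must be $\Q_p$ itself, and we get a semi-algebraic ring isomorphism $\cO\to\Z_p$.

Consequently every semi-algebraic subset of $\cO^n$ is definable from the ring operations of $\cO$, and hence in the reduct. The set $\cO$ contains a ball $c+p^k\Z_p$, and $x\mapsto c+p^kx$ is definable from addition. So every semi-algebraic subset of $\Z_p^n$ is definable in the reduct, including the graph of multiplication.
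\end{proof}

\begin{thebibliography}{99}

\bibitem{CH} B. Castle and A. Hasson, \emph{Topologically 1-based t-minimal structures}, preprint, 2025.

\bibitem{CHY} B. Castle, A. Hasson and J. Ye, \emph{Zilber's trichotomy in Hausdorff geometric structures}, preprint, 2024.

\bibitem{CHRV} R. Cluckers, I. Halupczok, S. Rideau-Kikuchi and F. Vermeulen, \emph{Hensel minimality II: Mixed characteristic and a diophantine application}, Forum Math. Sigma 11 (2023).

\bibitem{CL} R. Cluckers and E. Leenknegt, \emph{A version of $p$-adic minimality}, J. Symbolic Logic 77 (2012).

\bibitem{DM} F. Delon and F. Maalouf, \emph{Group construction in non-trivial geometric $C$-minimal structures}, preprint.

\bibitem{HM} D. Haskell and D. Macpherson, \emph{A version of $o$-minimality for the $p$-adics}, J. Symbolic Logic 62 (1997).

\bibitem{J} W. Johnson, \emph{Generic differentiability and $P$-minimal groups}, arXiv:2404.17234.

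\bibitem{KL} T. Kuijpers and E. Leenknegt, \emph{Differentiation in $P$-minimal structures and a $p$-adic Local Monotonicity Theorem}, J. Symbolic Logic 79 (2014).

\bibitem{L1} E. Leenknegt, \emph{Cell decomposition for semibounded $p$-adic sets}, arXiv:1205.4178.

\bibitem{L2} E. Leenknegt, \emph{Reducts of $p$-adically closed fields}, Arch. Math. Logic 53 (2014).

\bibitem{M} F. Maalouf, \emph{Construction d'un groupe dans les structures $C$-minimales}, J. Symbolic Logic 73 (2008).

\bibitem{MPP} D. Marker, Y. Peterzil and A. Pillay, \emph{Additive reducts of real closed fields}, J. Symbolic Logic 57 (1992).

\bibitem{PS} Y. Peterzil and S. Starchenko, \emph{A trichotomy theorem for $o$-minimal structures}, Proc. London Math. Soc. 77 (1998).

\bibitem{P} A. Pillay, \emph{On fields definable in $\Q_p$}, Arch. Math. Logic 29 (1989).

\bibitem{W} A. Weil, \emph{Basic Number Theory}, Springer, 1967.

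\bibitem{Z} E. Zelmanov, \emph{On periodic compact groups}, Israel J. Math. 77 (1992).

\end{thebibliography}

\end{document}
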